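\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\pf}{\smallskip\noindent{\bf Proof.} }

\begin{document}
\title[]{Is the Boltzmann equation without angular cutoff ill-posed for data with finite mass, energy and entropy?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global renormalized solutions of the Boltzmann equation with long range interactions were constructed by Alexandre and Villani, and their uniqueness has remained open. We show that it fails for every repulsive potential $|x|^{-\nu}$ with $\nu>2$. For a dense set of smooth initial data there is a continuum of classical solutions, all with bounded mass, energy and entropy densities. The solutions come from a linear instability, in logarithmic time, of a self similar family of thin beams.
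\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the initial value problem for the Boltzmann equation in $R^3_x\times R^3_v$,
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f_0\ge0 .
\end{equation}
The collision operator is
\[
Q(F,G)(v)=\int_{R^3}\int_0^{\pi/2}\int_{S^1}|z|^\gamma b(\theta)\big(F(v_*')G(v')-F(v_*)G(v)\big)\,d\eta\,d\theta\,dv_* ,
\]
where $z=v-v_*$, the vector $\eta$ runs over the unit circle orthogonal to $z$, and
\begin{equation}\label{vprime}
v'=v-\sin^2(\theta/2)\,z+\tfrac12|z|\sin\theta\;\eta,\qquad v_*'=v+v_*-v'.
\end{equation}
Throughout we assume
\begin{equation}\label{hyp}
c\,\theta^{-1-2s}\le b(\theta)\le C\,\theta^{-1-2s},\qquad 0<s<\tfrac12,\qquad 0<\beta:=\gamma+2s<1 .
\end{equation}
After the usual symmetrization, the potential $|x|^{-\nu}$ gives $s=1/\nu$ and $\gamma=1-4/\nu$. Thus \eqref{hyp} holds for all $\nu>2$, that is, for hard potentials, Maxwell molecules and moderately soft potentials.

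The equation is invariant under the scalings
\[
f(t,x,v)\to\lambda\mu^{3+\gamma}f(\lambda t,\lambda\mu x,\mu v),\qquad\lambda,\mu>0 .
\]
For the Navier-Stokes equations, Jia and \v Sver\'ak \cite{JS} observed that a scaling symmetry can turn instability into non-uniqueness. The linearization at a scale invariant solution has coefficients of size $1/t$. If it is unstable in the time $\log t$, some perturbation grows like a positive power of $t$, and this perturbation has zero initial value. To use the idea one must find an unstable object, and then control a nonlinear equation whose singular lower order terms are large. We do both for \eqref{BE}.

Our unstable object is a sequence of cold, thin, coaxial hollow beams which never touch. Beam $j$ is a rescaled copy of beam $j-1$, with time scale $t_j=10^{-4j}$, and it overtakes beam $j-1$ by passing through its hole. We shrink the transverse variables faster than the longitudinal ones. This is a symmetry of the leading order, small angle, part of $Q$.

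A stray particle running along the inside of beam $j$ knocks particles out of it by grazing collisions. Some of these later run along the inside of beam $j-1$, and the process repeats. If $I_j$ measures how much beam $j$ is exposed to stray particles and $A$ is the amplitude of the beams, we will find
\begin{equation}\label{model}
I_{j-1}\ge c_0A\,I_j .
\end{equation}
For large $A$ this is growth like a high power of $t$. On the other hand, the rate of kicks of a given size is proportional to $|z|^\beta$. Since $\beta>0$, a cold beam has almost no effect on itself, and so there is also a solution in which the process does not start at $t=0$.

\begin{theorem}\label{th1}
Assume \eqref{hyp}. Let $0\le\varphi\in C_c^\infty(R^6)$ vanish for $x$ in a neighborhood of the $x_1$-axis, and let $\epsilon_0>0$. There exist $T>0$ and $0\le h_0\in C^\infty(R^6)$, supported in $\{|x|<\epsilon_0\}$, with
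\[
\iint h_0\,(1+|v|^2+|\log h_0|)\,dx\,dv<\epsilon_0,
\]
such that \eqref{BE} with $f_0=\varphi+h_0$ has a continuum of distinct nonnegative solutions $f\in C^1([0,T]\times R^6)$. Each of them satisfies
\begin{equation}\label{hydro}
\sup_{t,x}\int f\,(1+|v|^2+|\log f|)\,dv+\sup_t\iint f\,(1+|x|^2+|v|^3+|\log f|)\,dx\,dv<\infty,
\end{equation}
the local conservation laws for mass, momentum and energy, and the entropy inequality with the full dissipation term.
\end{theorem}

\begin{theorem}\label{th2}
Assume \eqref{hyp}. Consider the initial data with finite mass, energy and entropy which admit a continuum of global renormalized solutions in the sense of \cite{AV}. They are dense among the nonnegative functions in $L^1\big((1+|x|^2+|v|^2)\,dx\,dv\big)$.
\end{theorem}

\noindent{\bf Remarks.} For a bounded cutoff kernel, \eqref{hydro} implies uniqueness by Gronwall's inequality in $L^1$. So Theorem \ref{th1} depends in an essential way on grazing collisions. The function $h_0$ is unbounded and has unbounded velocity support. We prove nothing about $\nu\le2$ or about the Landau equation.

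\smallskip
The main difficulty is that \eqref{model} is only a lower bound. The available upper bound for the growth is much larger, so the usual construction of an unstable manifold does not apply. We use a shooting argument instead. We start at a small time with a few stray particles, and increase their number until a weighted $L^1$ norm of the perturbation first touches the barrier $t^p$. Below the barrier, velocity averaging keeps the perturbation small in a strong norm, for an exponent $p$ \emph{independent of $A$}. We then take $A$ large. Wherever the barrier is touched, \eqref{model} carries a lower bound from there to the time $T$.

Let us recall what is known. Renormalized solutions were introduced for cutoff kernels by DiPerna and Lions \cite{DL}, and for long range interactions by Alexandre and Villani \cite{AV}; see also \cite{LN}. Without cutoff, uniqueness is known near equilibrium \cite{GS}, and in classes of bounded solutions with additional regularity and decay \cite{AMUXY1,AMUXY2,HST}. Pointwise bounds as in \eqref{hydro}, together with the absence of vacuum, give a priori regularity estimates \cite{IS}.

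The closest earlier results are the recent preprints \cite{OAI1,OAI2}, which prove non-uniqueness for hard spheres on the torus. We do not use them. As far as we know, there was no example without angular cutoff. Gismondi, Golding and Novack \cite{GGN} conjectured, among other things, that renormalized solutions of the Boltzmann and Landau equations are not unique for a dense class of data. Theorem \ref{th2} proves this statement for the kernels \eqref{hyp}.

Besides the strategy of \cite{JS}, we borrow the following ideas. Vishik \cite{Vishik} and Albritton, Bru\'e and Colombo \cite{ABC} used a large amplitude to make an instability dominate the effect of scaling. Instabilities passed from one scale to the next appear in \cite{HQSZ1,HQSZ2}. The control of a high norm by a growing low norm goes back to Guo and Strauss \cite{GuoS}, velocity averaging to \cite{GLPS}, the $L^1$ comparison with a regular solution to Lions \cite{Lions}, and the jump process of Section 5 to Tanaka \cite{Tanaka}.

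\section{Properties of $Q$}

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $0\le\epsilon\le1$ let $Q_\epsilon$ be the collision operator with kernel
\[
B=\Phi(|z|)\,b(\theta)1_{\theta\ge\epsilon},\qquad\Phi(r)=r^\gamma\chi(\epsilon r).
\]
Thus $Q_0=Q$. Note that $-1<\gamma<1$, that $|\Phi^{(k)}(r)|\le Cr^{\gamma-k}$, and that $\Phi(r)/r$ is nonincreasing. The constants in this section do not depend on $\epsilon$. We write $\gamma_-=\min(\gamma,0)$ and $\jp v=(1+|v|^2)^{1/2}$.

Derivatives in $x$ and $v$ act on $Q_\epsilon$ by the Leibniz rule, and
\begin{equation}\label{weak}
\int Q_\epsilon(F,G)\,\phi\,dv=\int B\,F_*\,G\,(\phi'-\phi).
\end{equation}
From \eqref{vprime} we have
\begin{equation}\label{energy}
|v'|^2=|v|^2\cos^2(\theta/2)+|v_*|^2\sin^2(\theta/2)+O(\theta|v||v_*|).
\end{equation}
We also use the change of variables from the cancellation lemma of \cite{ADVW}. For fixed $v_*$ and $\theta$ it reads
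\begin{equation}\label{cancel}
\iint\Phi(|z|)\,\phi(v')\,d\eta\,dv=2\pi\int\cos^{-3}(\theta/2)\,\Phi\Big(\frac{|z|}{\cos(\theta/2)}\Big)\phi(v)\,dv .
\end{equation}
More generally, fix $v_*$ and $\sigma=(v'-v_*')/|z|$, and let $v_\tau=v+\tau(v'-v)$, $0\le\tau\le1$. The map $v\mapsto v_\tau$ is injective with Jacobian at least $1/8$. It changes $|v-v_*|$, and the angle between $v-v_*$ and $\sigma$, by at most a factor $2$.

The same substitution, applied to $v_*\mapsto y=v_*'$ in the gain term, gives
\[
Q_\epsilon(F,G)(v)=\int k_G(v,y)F(y)\,dy,
\]
where, with $r=|v-y|$ and $\eta\perp v-y$,
\begin{equation}\label{kernel}
k_G(v,y)=\int_\epsilon^{\pi/2}\!\!\int_{S^1}b(\theta)\Big[\frac{\Phi(r/\cos\frac\theta2)}{\cos^3\frac\theta2}\,G\big(v+r\tan\tfrac\theta2\;\eta\big)-\Phi(r)G(v)\Big]d\eta\,d\theta .
\end{equation}

\begin{lemma}\label{lm:kernel}
We have
\begin{equation}\label{kpoint}
|k_G(v,y)|\le C\big(r^\gamma\|G\|_\infty+r^\beta\|G\|_\infty^{1-2s}\|\nabla G\|_\infty^{2s}\big).
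\end{equation}
If $\epsilon>0$ and $0\le G\in C_c^1$, then $\int|k_G(v,y)|\,dv\le2\int_{\supp G}|k_G(v,y)|\,dv$.
\end{lemma}

\pf The bracket in \eqref{kernel} is bounded by
\[
Cr^\gamma\big(\theta^2\|G\|_\infty+\min\{\|G\|_\infty,\ r\theta\|\nabla G\|_\infty\}\big).
\]
Since $2s<1$, integration gives \eqref{kpoint}. For the second claim, $k_G\ge0$ outside $\supp G$, and $\int k_G\,dv=0$ by \eqref{weak}.\qed

\medskip
Fix $\mu\in(2s,1)$, and let
\[
\|F\|_*:=\sup_v\int|F(v_*)|\jp{v_*}^9(1+|v-v_*|^{\gamma_-})\,dv_* .
\]

\begin{lemma}\label{lm:L2}
For $\epsilon>0$ and Schwartz functions $F,G$ of $v$,
\begin{align}
\|Q_\epsilon(F,G)\|_{H^{-1}}&\le C\|\jp v^4F\|_{L^2}\|\jp v^4G\|_{L^2},\label{Q1}\\
\|\jp v^4Q_\epsilon(F,G)\|_{L^2}&\le C\|\jp v^{14}F\|_{L^2}\|\jp v^{14}G\|_{H^\mu},\label{Q2}\\
\|\jp v^4Q_\epsilon(F,G)\|_{L^2}&\le C\|\jp v^{14}F\|_{H^{-1/2}}\|\jp v^{14}G\|_{W^{1,\infty}}.\label{Q3}
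\end{align}
If $F\ge0$, then
\begin{equation}\label{Q4}
\int\jp v^8G\,Q_\epsilon(F,G)\,dv\le C\|F\|_*\|\jp v^4G\|_{L^2}^2 .
\end{equation}
\end{lemma}

\pf In \eqref{weak} use $|\phi'-\phi|\le\theta|z|\int_0^1|\nabla\phi(v_\tau)|\,d\tau$ and $|z|^{\gamma+1}\le C\jp v^2\jp{v_*}^2$. Since $\theta b$ is integrable, the Cauchy-Schwarz inequality and the substitution $v\mapsto v_\tau$ give \eqref{Q1}.

For \eqref{Q2} take $\phi=\jp v^4\psi$ with $\|\psi\|_{L^2}=1$, and write \eqref{weak} as
\[
\int BF_*\big((G\phi)'-G\phi\big)+\int BF_*(G-G')\phi' .
\]
By \eqref{cancel} the first term is at most $C\iint|F_*||z|^\gamma|G\phi|$. In the second term consider the angles $\theta\sim2^{-k}$. We have
\[
\jp{v'}^4|z|^\gamma(1+|z|)\le C|z|^{\gamma_-}\jp{v_\tau}^6\jp{v_*}^6,\qquad
\sup_v\int|F_*|\jp{v_*}^6|z|^{\gamma_-}dv_*\le C\|\jp v^8F\|_{L^2}.
\]
Arguing as for \eqref{Q1}, this piece is at most $C\|\jp v^8F\|_{L^2}$ times either $2^{2sk}\|\jp v^6G\|_{L^2}$ or $2^{(2s-1)k}\|\jp v^6G\|_{H^1}$. We interpolate and sum over $k$.

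For \eqref{Q3}, note that every point $\xi$ of the segment from $v$ to $v+r\tan\frac\theta2\,\eta$ satisfies $|\xi-y|\ge|v-y|$. Hence $\jp v\le C\jp y\jp\xi$. From \eqref{kernel} and its derivative in $y$ we get
\[
|k_G|+r|\nabla_yk_G|\le Cr^\gamma(1+r)\jp y^9\jp v^{-9}\,\|\jp\cdot^9G\|_{W^{1,\infty}} .
\]
As $\gamma>-1$, the norm of $\jp y^{-14}k_G(v,y)$ in $W^{1,3/2}(R^3_y)\subset H^{1/2}(R^3_y)$ is at most $C\jp v^{-7}\|\jp\cdot^9G\|_{W^{1,\infty}}$. This gives \eqref{Q3}.

Finally let $H=\jp v^4G$, $m=\jp{v'}^4/\jp v^4$ and $c_\theta=\cos(\theta/2)$. The left side of \eqref{Q4} equals
\[
\int BF_*(mHH'-H^2)\le\frac12\int BF_*(c_\theta^4H'^2-H^2)+\frac12\int BF_*(c_\theta^{-4}m^2-1)H^2 .
\]
The first integral is nonpositive by \eqref{cancel} and the monotonicity of $\Phi(r)/r$. By \eqref{energy}, $m^2\le c_\theta^8+C\theta\jp{v_*}^8\jp v^{-1}$. Since $\gamma<1$, \eqref{Q4} follows.\qed

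\medskip
We need velocity averaging in the following form.

\begin{lemma}\label{lm:avg}
Let $\partial_th+v\cdot\nabla_xh=S$ on $J\times R^6$, where $J$ is an interval with $|J|\le1$. For every $Z\ge2$,
\[
\int_J\|h\|^2_{L^2_xH^{-1/2}_v}dt\le\frac CZ\sup_J\Big(\|h\|_{L^2}^2+\|S\|^2_{L^2_xH^{-1}_v}\Big)+CZ^{10}\sup_J\|h\|^2_{H^{-1}(R^6)} .
\]
\end{lemma}

\pf We may assume $|J|\ge1/Z$. Let $(\xi,\zeta)$ be the variables dual to $(x,v)$. The regions $\{|\zeta|>Z\}$ and $\{|\zeta|\le Z,\ |\xi|\le Z^5\}$ are bounded directly.

For $|\xi|>Z^5$ let $\phi(t)=\hat h(t,\xi,\zeta_0-t\xi)$, so that $\phi'=\hat S$ along this line. The times in $J$ with $|\zeta_0-t\xi|\le Z$ form an interval $J_0$ of length at most $2Z/|\xi|$. If it is not empty, choose an interval $J_0\subset J_1\subset J$ of length $2Z^2/|\xi|$. On $J_1$ we have $|\zeta_0-t\xi|\le3Z^2$. Hence
\[
\int_{J_0}|\phi|^2\le2\frac{|J_0|}{|J_1|}\int_{J_1}|\phi|^2+2|J_0||J_1|\int_{J_1}|\phi'|^2\le\frac CZ\int_J\Big(|\phi|^2+\frac{|\phi'|^2}{\jp{\zeta_0-t\xi}^2}\Big).
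\]
Now integrate in $\zeta_0$ and $\xi$.\qed

\section{A self similar family of beams}

Fix $\kappa$ with $\kappa\min(\beta,2s)\ge20$. The other parameters will be chosen in the order
\[
n,\ p\ \text{(large)},\quad A\ \text{(large)},\quad\Lambda\le10^{-3}\ \text{(small)},\quad P\ \text{(large)},\quad j_0\ \text{(large)}.
\]
Exponents denoted by $L$ depend only on the kernel and $\kappa$. Constants $c_0,C_0$ may depend also on $n$. Constants $c,C$ may depend on $\varphi$ and on all the parameters \emph{except} $j_0$. We increase $j_0$ whenever necessary.

Let $M=4\sqrt P$ and, for $j\ge j_0$,
\begin{gather*}
r_j=100^{-j},\qquad t_j=r_j^2,\qquad V_j=r_j^{-1},\qquad U_j=(V_j,0,0),\qquad T=t_{j_0},\\
u_j=r_j^\kappa,\qquad\ell_j=u_jt_j,\qquad\delta_j=u_j/M,\qquad\rho_j=A\Lambda^{-1}u_j^{2s}r_j^{\beta-2},\qquad F_j=\rho_j\delta_j^{-3}.
\end{gather*}
By the choice of $\kappa$,
\begin{equation}\label{weakcoupling}
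F_j\,u_j^{3+\gamma_-}\le Cr_j^{18}.
\end{equation}

Write $x=(x_1,x_\perp)$. Fix nonnegative smooth functions $\chi_0,\chi_1,\chi_2$ as follows. The function $\chi_0$ is supported in the unit ball and has integral $1$. The function $\chi_1\le1$ is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. The function $\chi_2\le1$ is supported in $[1,10]$ and equals $1$ on $[2,9]$. The $j$-th beam is the solution of the free transport equation
\[
G_j(t,x,v)=F_j\,\chi_0\Big(\frac{v-U_j}{\delta_j}\Big)\,\chi_1\Big(\frac{x_1-tv_1-r_j}{\Lambda r_j}\Big)\,\chi_2\Big(\frac{|x_\perp-tv_\perp|}{\ell_j}\Big).
\]
Its density is $\varrho_j(t,x)=\int G_j\,dv\le\rho_j$. For $0\le t\le1$ define
\begin{align*}
\Omega_j^0&=\{|x_1-r_j|\le\Lambda r_j,\ \ell_j\le|x_\perp|\le10\ell_j\},\\
\Omega_j(t)&=\{{\rm dist}(x-tU_j,\Omega_j^0)\le u_jt+\ell_j/100\},\\
\Sigma_j(t)&=\{|x_1-r_j-V_jt|\le3\Lambda r_j\}.
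\end{align*}
On $\Omega_j(t)$ we have $|x_1-r_j-V_jt|\le2\Lambda r_j$, so $\Omega_j(t)$ lies in the slab $\Sigma_j(t)$.

\begin{lemma}\label{lm:geom}
Let $i<j$. The slabs $\Sigma_i(t)$ and $\Sigma_j(t)$ meet only if $|t/(r_ir_j)-1|\le7\Lambda$. For $t\le2r_ir_j$ we have $0.9\,\ell_i\le|x_\perp|\le11\ell_i$ on $\Omega_i(t)$, and $|x_\perp|\le\ell_i/100$ on $\Omega_j(t)$. In particular, the sets $\Omega_j(t)$ are pairwise disjoint.
\end{lemma}

\pf The centers of the two slabs differ by $(r_i-r_j)(1-t/(r_ir_j))$, which gives the first claim. If $t\le2r_ir_j$, then $u_it\le\ell_i/50$ and $11\ell_j+u_jt\le\ell_i/100$.\qed

\medskip
Next we account for the collisions of a beam with itself.

\begin{lemma}\label{lm:approx}
There are smooth $g_j\ge0$ with $g_j(0)=G_j(0)$, supported in $\{x\in\Omega_j(t),\ |v-U_j|\le u_j\}$, with the following property. If $R_j=(\partial_t+v\cdot\nabla_x)g_j-Q(g_j,g_j)$, then for $0\le t\le1$ and $|\alpha|\le7$,
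\begin{equation}\label{approx}
|\partial_{x,v}^\alpha(g_j-G_j)|\le Cr_j^{16}F_j\ell_j^{-|\alpha|},\qquad|\partial^\alpha_{x,v}R_j|\le Cr_j^{P-L}t^P .
\end{equation}
\end{lemma}

\pf We drop the index $j$. Let $G^{(0)}=G$, and for $1\le k\le P$ solve
\[
(\partial_t+v\cdot\nabla_x)G^{(k)}=\sum_{k'+k''=k-1}Q(G^{(k')},G^{(k'')}),\qquad G^{(k)}(0)=0 .
\]
Collisions conserve $|v-U|^2+|v_*-U|^2$. By induction, $G^{(k)}$ is therefore supported where $|v-U|^2\le(k+1)\delta^2\le u^2/4$, and where ${\rm dist}(x-tU,\Omega^0)\le ut$.

For functions $H_1,H_2$ supported in $|v-U|\le u$, \eqref{kpoint} gives
\[
|Q(H_1,H_2)|\le Cu^{3+\gamma}\|H_1\|_\infty\big(\|H_2\|_\infty+u\|\nabla_vH_2\|_\infty\big).
\]
Each derivative of $G$ costs at most $C/\ell$, and $u/\ell=r^{-2}$. So \eqref{weakcoupling} and induction give $|\partial^\alpha G^{(k)}|\le C_\alpha F\ell^{-|\alpha|}(r^{16}t)^k$ for all $\alpha$. The sum $\bar G=\sum_{k\le P}G^{(k)}$ solves the Boltzmann equation up to an error which obeys this bound with $k=P$.

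Let $m(t)$ be the maximum of the negative part $\bar G_-$. At a negative minimum of $\bar G(t)$, formula \eqref{kernel} gives $k_{\bar G}(v,y)\ge-C|v-y|^\gamma m$. Hence $Q(\bar G_+,\bar G)\ge-Cm$ at that point. Also $|Q(\bar G_-,\bar G)|\le Cm$. Thus $m'\le Cm+CF(r^{16}t)^P$, and $m\le CF(r^{16}t)^Pt$.

Now set $g=\bar G+CF(r^{16}t)^Pt\,\tilde\chi$. Here $\tilde\chi\ge0$ is a cutoff which equals $1$ on $\supp\bar G$, has the support required in the lemma, and varies on the scale $\ell$.\qed

\medskip
The same construction with all scales equal to $1$, applied to $\varphi$, gives a smooth compactly supported $g_\varphi\ge0$. It has initial value $\varphi$, and its error is $O(t^P)$ together with its derivatives. For $t\le T$ it vanishes in a fixed tube around the $x_1$-axis, and this tube contains all the sets $\Omega_j(t)$. Let
\[
g=g_\varphi+\sum_{j\ge j_0}g_j,\qquad h_0=\sum_{j\ge j_0}G_j(0),\qquad X=\big(1+|x|^2/t^2\big)^{1/2}.
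\]
The sums are locally finite in $v$, so $g$ and $h_0$ are smooth. The terms have disjoint spatial supports, so they do not interact. We have
\begin{equation}\label{Xsize}
c_0V_j(1+t_j/t)\le X\le C_0V_j(1+t_j/t)\quad\text{on }\Omega_j(t).
\end{equation}
From \eqref{weakcoupling} and \eqref{approx} we obtain, for $0<t\le T$ and $|\alpha|\le7$,
\begin{equation}\label{gbounds}
|v|\le2X\ \text{ on }\supp g,\qquad\|g(t,x,\cdot)\|_*\le C,\qquad|\partial^\alpha g|\le CX^L\le C(\jp x/t)^L .
\end{equation}

The sensitivity of a beam to stray particles is measured by
\[
q_j(t,x)=|\supp G_j(t,x,\cdot)|\;\|G_j(t,x,\cdot)\|_\infty^{1-2s}\,\|\nabla_vG_j(t,x,\cdot)\|_\infty^{2s}.
\]

\begin{lemma}\label{lm:sens}
For $\epsilon>0$,
\begin{gather}
\int|k_{g_j}(v,y)|\,dv\le\big(C_0q_j+Cr_j^{12}\big)(1+|y-U_j|)^\beta,\label{sens1}\\
q_j\le C_0A\Lambda^{-1}M^{2s}\,V_j^{-\beta}\,t_j^{-1}\min(1,Mt_j/t)^{2-2s}.\label{sens2}
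\end{gather}
If $t\le Kt_j$, then $q_j\le C(K)V_j^{-\beta}t_j^{-1}(\varrho_j/\rho_j)^{(1-2s)/4}$.
\end{lemma}

\pf By Lemma \ref{lm:kernel}, the left side of \eqref{sens1} is at most
\[
4\int_{\supp G_j}|k_{G_j}|\,dv+2\int_{|v-U_j|\le u_j}|k_{g_j-G_j}|\,dv .
\]
We apply \eqref{kpoint}, \eqref{weakcoupling}, \eqref{approx} and the bound $F_ju_j^3\ell_j^{-2s}\le Cr_j^{-4}$.

Let $\tilde\delta=\min(\delta_j,\ell_j/t)=\delta_j\min(1,Mt_j/t)$. The velocity support of $G_j$ has measure at most $C_0\delta_j\tilde\delta^2$, and $|\nabla_vG_j|\le C_0F_j/\tilde\delta$. This gives \eqref{sens2}. For $t\le Kt_j$ the gradient bound also implies $\sup_vG_j\le C(K)F_j(\varrho_j/\rho_j)^{1/4}$.\qed

\section{The perturbation equation with singular lower order terms}

For $N\ge j_0$ let $g^N=g_\varphi+\sum_{j_0\le j\le N}g_j$ and $\tau=t_{N+1}$. Let $\psi\ge0$ be a standard bump function with integral $1$, supported in the ball of radius $\ell_{N+1}$ in $R^6$ centered at
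\[
x=(2r_{N+1},\,5\ell_{N+1},\,0),\qquad v=(V_{N+1},\,450u_N,\,0).
\]
For $a\ge0$ we consider the problem
\begin{equation}\label{reg}
\partial_tf+v\cdot\nabla_xf=Q_\epsilon(f,f),\qquad f(\tau)=g^N(\tau)+a\psi .
\end{equation}
The perturbation $e=f-g^N$ satisfies
\begin{equation}\label{eq:e}
\partial_te+v\cdot\nabla_xe=Q_\epsilon(f,e)+Q_\epsilon(e,g^N)-R,
\end{equation}
where $R=(\partial_t+v\cdot\nabla_x)g^N-Q_\epsilon(g^N,g^N)$.

As $\epsilon\to0$, $Q_\epsilon(g^N,g^N)$ tends to $Q(g^N,g^N)$ with all derivatives, and the supports stay in a compact set. By \eqref{approx}, for large $P$ we can therefore fix $0<\epsilon=\epsilon(N)\le u_N^2$ such that
\begin{equation}\label{noise}
\|X^{2n}R\|_{L^1}+\|\jp v^4R\|_{H^6}\le Ct^{P-2n}\qquad\text{on }[\tau,T].
\end{equation}
No constant below depends on $N$ or $a$.

The kernel of $Q_\epsilon$ is integrable in $\theta$, square integrable in $z$, and vanishes for $|z|\ge2/\epsilon$. Hence $Q_\epsilon$ is a bounded bilinear map, with tame estimates, on polynomially weighted spaces $H^m(R^6)$, $m\ge6$. By the usual iteration, \eqref{reg} has a unique local solution. It is nonnegative, belongs to the Schwartz class, depends continuously on $a$, and continues as long as its $H^6$ norm is bounded.

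Let $\Psi=(|v|^2-16X^2)_+^n$. We measure $e$ by
\[
D(t)=\iint\big(X^{2n}|e|+\Psi f\big)\,dx\,dv,\qquad E(t)^2=\sum_{|\alpha|\le6}\|\jp v^4\partial^\alpha e\|_{L^2}^2 .
\]
By \eqref{gbounds}, $f=|e|$ where $|v|>2X$. Thus $D$ is comparable to $\iint(X+|v|)^{2n}|e|$, with constants depending only on $n$.

\begin{lemma}\label{lm:high}
Let $L_0$ be given, and let $n$ and $p$ be large, depending only on $L_0$, $\kappa$ and the kernel. If $D(t)\le t^p$ on an interval $[\tau,T']\subset[\tau,T]$, then on this interval
\begin{equation}\label{high}
E(t)\le Ct\le\tfrac12,\qquad\big\|\jp{(x,v)}^{L_0}e\big\|_{C^2(R^6)}\le Ct^{L_0}.
\end{equation}
\end{lemma}

\pf Since $a\le D(\tau)\le\tau^p$, we have $E(\tau)\le C\tau^{p-L}\le\tau$. By continuity we may assume $E\le1$.

Write $e=\sum_{k\ge0}e_k$, using a dyadic partition of unity with $\jp{(x,v)}\sim2^k$ on $\supp e_k$. Then $\|e_k\|_{H^6}\le C$ and $\|e_k\|_{H^{-4}}\le C\|e_k\|_{L^1}\le C2^{-2nk}t^p$. Hence
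\begin{equation}\label{interp}
\|e_k\|_{H^m}\le C(2^{-2nk}t^p)^{(6-m)/10},\qquad0\le m\le6 .
\end{equation}
For any prescribed $L_1$, large $n$ and $p$ therefore give
\begin{equation}\label{lower}
\big\|\jp{(x,v)}^{L_1}e\big\|_{H^{5+\mu}}\le Ct^{L_1}.
\end{equation}
This implies the second estimate in \eqref{high}. With \eqref{gbounds} it also gives $\|f\|_*\le C$ and $\|\jp v^{14}f\|_{W_v^{1,\infty}}\le C(\jp x/t)^L$.

Apply $\partial^\alpha$ to \eqref{eq:e}, $|\alpha|\le6$, and pair with $\jp v^8h$, where $h=\partial^\alpha e$. The transport term contributes at most $CE^2$. Consider any collision term in which each factor $e$ carries at most five derivatives. By \eqref{Q2}, \eqref{gbounds} and \eqref{lower}, with $L_1$ large, its weighted $L^2$ norm is at most $Ct$. In the terms quadratic in $e$ we put the factor with at most three derivatives in $L^\infty_x$.

The only remaining terms are $Q_\epsilon(f,h)$ and $Q_\epsilon(h,f)$ with $|\alpha|=6$. By \eqref{Q4} the first contributes at most $CE^2$. By \eqref{Q3},
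\[
\|\jp v^4Q_\epsilon(h,f)\|_{L^2}\le C\sum_k(2^k/t)^L\|h_k\|_{L^2_xH_v^{-1/2}},\qquad h_k=\partial^\alpha e_k .
\]
From \eqref{eq:e}, \eqref{Q1} and \eqref{interp},
\[
\|(\partial_t+v\cdot\nabla_x)h_k\|_{L^2_xH_v^{-1}}\le C(2^k/t)^L,\qquad\|h_k\|^2_{H^{-1}}\le C(2^{-2nk}t^p)^{1/5}.
\]
Use Lemma \ref{lm:avg} on $J=[t/2,t]\cap[\tau,T']$, with $Z=2(2^{2nk}t^{-p})^{1/55}$. We get
\[
\int_J\|h_k\|^2_{L^2_xH_v^{-1/2}}\le C(2^k/t)^{2L}(2^{-2nk}t^p)^{1/55}.
\]
For large $n$ and $p$ it follows that $\int_J\|\jp v^4Q_\epsilon(h,f)\|_{L^2}\le Ct^2$. Summing over dyadic time intervals, we obtain $E(t)^2\le Ct^2+C\int_\tau^tE^2$. Thus $E\le Ct$, which is at most $\frac12$ for large $j_0$.\qed

\medskip
The parameters $A$, $\Lambda$ and $P$ entered this proof only through the constants $C$. We fix $L_0\ge20\kappa$, large compared with the exponent in \eqref{gbounds}, and then we fix $n$. Define
\[
S_j(t)=\iint q_j\,(1+|v-U_j|)^\beta X^{2n}|e|\,dx\,dv .
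\]

\begin{lemma}\label{lm:low}
Let $p$ be large, depending only on $n$, $\kappa$ and the kernel. If $D\le t^p$ on $[\tau,T']$, then on this interval
\begin{equation}\label{low}
D'\le\frac{p-1}t\,D+C_0\sum_{j_0\le j\le N}S_j+Ct^{P-2n}.
\end{equation}
Moreover, with $\omega=\min(1-\beta,1-2s)$,
\begin{equation}\label{Sj}
\sum_jS_j\le C_0A\Lambda^{-1}M^{1+2s}\,\frac Dt,\qquad S_j\le C\min\Big(\frac t{t_j},\frac{t_j}t\Big)^\omega\frac Dt .
\end{equation}
\end{lemma}

\pf We have $|(\partial_t+v\cdot\nabla_x)X^2|\le C_0(X+|v|)^2/t$. So the transport term contributes at most $C_0D/t$ to $D'$.

Since $f\ge0$, we have $\int{\rm sign}(e)\,Q_\epsilon(f,e)\,dv\le0$. Next,
\[
\int|Q_\epsilon(e,g_j)|\,dv\le\int|e(y)|\int|k_{g_j}(v,y)|\,dv\,dy,
\]
and we use \eqref{sens1}. The term with $q_j$ gives $C_0S_j$. On $\Omega_j(t)$, \eqref{Xsize} implies
\begin{equation}\label{wt}
X^{2n}(1+|v-U_j|)^\beta\le C_0X^\beta(X+|v|)^{2n},\qquad X\le C_0/(r_jt).
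\end{equation}
Hence the terms with $r_j^{12}$ contribute at most $Ct^{-\beta}D$ in total. The same bound holds for the contribution of $g_\varphi$. The term $R$ is bounded by \eqref{noise}.

It remains to estimate
\[
\int Q_\epsilon(f,f)\Psi\,dv=\frac12\int Bff_*(\Psi'+\Psi_*'-\Psi-\Psi_*).
\]
By symmetry we may assume $|v|\ge|v_*|$. The bracket vanishes if $|v|\le2X$. Otherwise $f(v)=|e(v)|$. Since $\Psi$ is a convex function of $|v|^2$, \eqref{energy} and its analogue for $v_*'$ bound the bracket from above by $C_0\theta|v|^{2n-1}|v_*|$. As $\gamma<1$, this term contributes at most $C_0\sup_x\|f\|_*D\le CD$.

For $p\ge C_0+2$ and small $T$ we obtain \eqref{low}. Finally, \eqref{sens2}, \eqref{Xsize} and \eqref{wt} give
\[
S_j\le C_0A\Lambda^{-1}M^{2s}\,t_j^{-1}(1+t_j/t)^\beta\min(1,Mt_j/t)^{2-2s}D .
\]
This implies the second bound in \eqref{Sj}. For the first, sum separately over $t_j\ge t$, over $t/M\le t_j<t$, and over $t_j<t/M$.\qed

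\medskip
We now fix $p$. Once $A$ and $\Lambda$ have been chosen, we take $P$ so large that
\begin{equation}\label{Pchoice}
P-2n\ge p+C_0A\Lambda^{-1}M^{1+2s},
\end{equation}
where $C_0$ is the product of the constants in \eqref{low} and \eqref{Sj}. This is possible because $M=4\sqrt P$ and $1+2s<2$.

If $a=0$, then $D(\tau)=0$, and Gronwall's inequality gives
\begin{equation}\label{quiet}
D(t)\le Ct^{p+1}
\end{equation}
for as long as $D\le t^p$. By continuity and Lemma \ref{lm:high}, the solution with $a=0$ exists and satisfies \eqref{quiet} on all of $[\tau,T]$.

\section{Proof of the instability}

In this section $f$ solves \eqref{reg} on $[\tau,T]$ and satisfies $D\le t^p$. Let $0<\iota<1$ be a constant, to be fixed before $j_0$. Set
\[
H_j(t,x,v)=\varrho_j(t,x)\,|v-U_j|^\beta\;1_{\{\varrho_j\ge\iota\rho_j\}}\,1_{\{1\le|v-U_j|\le V_j^2\}} .
\]
The \emph{exposure} of beam $j$, and its natural size at the barrier, are
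\[
I_j(t)=\int_\tau^t\iint H_jf\,dx\,dv\,dt',\qquad b_j=u_j^{2s}\,r_j^{2n}\,t_j^p .
\]
On $\{H_j\ne0\}$ we have $g=0$, so $f=|e|$ there.

Consider the Markov process $(x(t),v(t))$ with $\dot x=v$, whose velocity jumps from $v$ to $v'$ at the rate $Bf(t,x,v_*)\,d\eta\,d\theta\,dv_*$. We start it at time $\tau$ with the finite measure $f(\tau)$. The rates are bounded, and by \eqref{weak} the forward equation is the linear equation with operator $Q_\epsilon(f,\cdot)$. So the distribution at time $t$ is $f(t)$. In particular, $I_j(t)$ is the integral over all paths of $\int_\tau^tH_j(t',x(t'),v(t'))\,dt'$.

For a function $F$ let
\[
\mathcal E[F](t)=\int|F(t,x(t),v_*)|\,|v(t)-v_*|^\beta\,dv_* .
\]
Since $|v'-v|\le\theta|z|$ and $2s<1$, for every $W>0$ we have
\[
\int Bf_*\min(1,|v'-v|/W)\,d\eta\,d\theta\,dv_*\le C_0W^{-2s}\,\mathcal E[f].
\]
Stop the process when the sum of the sizes of its jumps first reaches $W$. Chebyshev's inequality then gives the following fact.

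\smallskip
({\bf J}) Suppose that on some time interval $\int\mathcal E[f]\,dt\le W^{2s}/(4C_0)$ along every path, for as long as the sum of its jump sizes stays below $W$. Then, with probability at least $3/4$, the sum stays below $W$ on the whole interval.

\smallskip
For $i<j$ put $w=\ell_i/(r_ir_j)=u_ir_i/r_j$. We say that a state $(t',x,v)$ is \emph{aimed from $j$ at $i$} if $x\in\Omega_j(t')$ and $|v-U_j-\zeta|\le w/100$ for some vector $\zeta$ with
\begin{equation}\label{aim}
|\zeta|\le8w,\qquad4w\le|\zeta_\perp|\le5w,\qquad\zeta_\perp\cdot x_\perp\ge0 .
\end{equation}
At time $\tau$, every point of $\supp\psi$ is aimed from $N+1$ at $N$.

\begin{lemma}\label{lm:pass}
Let $\Lambda=c_0A^{-1/(2s)}$ with $c_0$ small. For each $K\ge1$ there is an integer $d=d(K)\ge1$, independent of $j_0$ and $N$, with $d(1)=1$, such that the following holds for large $j_0$. Let $j_0\le i=j-d$ and $j\le N+1$. Suppose that a path is aimed from $j$ at $i$ at a time $t'\le Kt_j$. Then, with conditional probability at least $1/2$, it satisfies $|v(t)-U_j|\ge3w$ for $t'\le t\le Kt_j$, and
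\begin{equation}\label{pass}
\int_{t'}^{t_i}H_i(t,x(t),v(t))\,dt\ge c_0A\,u_i^{2s}\,(r_j/r_i)^{1-\beta}.
\end{equation}
\end{lemma}

\pf Let $t_c=r_ir_j$ and $W=C_0A^{1/(2s)}w$, with $C_0$ large. We require $Kt_j\le t_c/100$, which holds if $K=d=1$. We will show that, with probability at least $(3/4)^2$, the jumps add up to less than $w/100$ on $[t',(1-7\Lambda)t_c]$, and to less than $W$ on the \emph{window} $|t/t_c-1|\le7\Lambda$.

For as long as these bounds hold, we have $|v(t)-U_j|\le2W$. Also $x(t)\in\Sigma_j(t)$, because $Wt_c\le C\ell_i$ is much smaller than $\Lambda r_j$ for fixed $d$ and large $j_0$. Before the window,
\[
|x_\perp(t)-x_\perp(t')-(t-t')\zeta_\perp|\le w(t-t')/50 .
\]
Together with \eqref{aim} this gives
\begin{equation}\label{outward}
|x_\perp(t)|\ge0.7\,|x_\perp(t')|+2w(t-t').
\end{equation}
At the beginning of the window $3.8\,\ell_i\le|x_\perp|\le5.1\,\ell_i$. During the window $x_\perp$ changes by at most $28\Lambda Wt_c$, which is less than $\ell_i/10$ by the choice of $\Lambda$. So the path stays away from $\supp g_\varphi$.

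To apply ({\bf J}) we estimate $\int\mathcal E[f]\,dt$ term by term.

\emph{The perturbation.} By \eqref{high}, $\mathcal E[e]\le Ct_i^{20\kappa}V_j^\beta$. This is $o(w^{2s})$ as $j_0\to\infty$.

\emph{The beam $j$.} We have $\int\mathcal E[g_j]\,dt\le C\rho_jt_cW^\beta\le C(d)\,w^{2s}W^\beta$. This is also $o(w^{2s})$, because $\beta>0$.

\emph{The beams $k>j$.} Their slabs meet $\Sigma_j$ only at times $t\le t_j/50$. If $t'\le t_j/50$, then $|x_\perp(t')|\ge0.9\,\ell_j$. By \eqref{outward} and Lemma \ref{lm:geom}, the path misses these beams.

\emph{The beams $k<i$.} Their slabs meet $\Sigma_j$ only after the window.

\emph{The beams $i\le k<j$.} The slab $\Sigma_k$ meets $\Sigma_j$ during a time at most $14\Lambda r_kr_j$. Moreover $\int g_k\,dv\le2\rho_k$, and the relative speed is at most $2V_j$. Hence
\begin{equation}\label{column}
\int\mathcal E[g_k]\,dt\le C_0\rho_kV_j^\beta\Lambda r_kr_j=C_0A\,u_k^{2s}(r_j/r_k)^{1-\beta}.
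\end{equation}
For $k=i$ this contribution occurs only in the window, and it is at most $C_0Aw^{2s}$. This determines the constant in $W$.

For $i<k<j$ the contribution occurs only before the window. If $r_k\ge4Kr_j$, then \eqref{outward} gives $|x_\perp(t)|\ge wr_kr_j\ge100\,\ell_k$ while the slabs meet, so the path misses beam $k$. The remaining indices contribute at most $C(K)Au_j^{2s}$ in total. This is an arbitrarily small multiple of $w^{2s}$ when $d$ is large. When $d=1$ there are no such indices.

Two applications of ({\bf J}) now prove the claim about the jumps, and with it the lower bound for $|v(t)-U_j|$. For such a path and for $|t/t_c-1|\le\Lambda/5$ we have
\[
|x_1-r_i-V_it|\le\Lambda r_i/4,\qquad3\ell_i\le|x_\perp|\le8\ell_i,\qquad V_j/2\le|v-U_i|\le V_i^2 .
\]
At these points $\varrho_i=\rho_i$. So the integral in \eqref{pass} is at least $c_0\rho_iV_j^\beta\Lambda r_ir_j$, which is \eqref{pass}.\qed

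\begin{lemma}\label{lm:transfer}
With $K$, $d$ and $i=j-d\ge j_0$ as above, and $j\le N$,
\[
I_i(t_i)\ge c_0A\,100^{-d(1-\gamma)}\,I_j(Kt_j).
\]
\end{lemma}

\pf Let $t'\le Kt_j$ and $H_j(t',x,v_*)\ne0$, and let $|v-U_j|\le\delta_j$. Then $|z|$ is comparable to $|v_*-U_j|$, and $\frac12\le|z|\le1/\epsilon$.

The plane orthogonal to $z$ contains a unit vector with zero first component. Hence at least a quarter of the circle of directions $\eta$ satisfies $|\eta_\perp|\ge1/\sqrt2$ and $\eta_\perp\cdot x_\perp\ge0$. For such $\eta$, consider the angles with $4w\le\frac12\theta|z||\eta_\perp|\le5w$. They are comparable to $w/|z|$ and exceed $\epsilon$. The vector $\zeta=\frac12\theta|z|\eta$ satisfies \eqref{aim}, and \eqref{vprime} gives $v'-v=\zeta+O(w^2)$. So the state after the jump is aimed from $j$ at $i$.

By \eqref{hyp}, the integral of $B$ over these $(\theta,\eta)$ is at least $c_0|v_*-U_j|^\beta w^{-2s}$. By \eqref{approx} and \eqref{high}, wherever $\varrho_j\ge\iota\rho_j$ we have
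\[
\int_{|v-U_j|\le\delta_j}f\,dv\ge\varrho_j-C\rho_jr_j^{16}-C\delta_j^3\ge\varrho_j/2 .
\]
Therefore the number of such jumps before time $Kt_j$, integrated over all paths, is at least $c_0w^{-2s}I_j(Kt_j)$.

By the strong Markov property, each of these jumps is followed by the event of Lemma \ref{lm:pass} with probability at least $1/2$. A path has at most one jump followed by that event, since it then stays away from $|v-U_j|\le\delta_j$ until time $Kt_j$. Thus \eqref{pass} holds on a set of paths of measure at least $\frac12c_0w^{-2s}I_j(Kt_j)$. It remains to note that $w^{-2s}u_i^{2s}(r_j/r_i)^{1-\beta}=(r_j/r_i)^{1-\gamma}$.\qed

\medskip
The ratio $b_{j-1}/b_j=100^{2s\kappa+2n+2p}$ does not depend on $A$. We fix $A$ so large that Lemma \ref{lm:transfer}, with $K=d=1$, gives
\begin{equation}\label{chain}
\frac{I_{j-1}(t_{j-1})}{b_{j-1}}\ge\frac{I_j(t_j)}{b_j},\qquad j_0<j\le N .
\end{equation}
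This fixes $\Lambda$, and then $P$ by \eqref{Pchoice}. We can now show that touching the barrier at any time leaves a trace on the first few beams.

\begin{theorem}\label{th:inst}
There are $\iota,c_*>0$ and an integer $d$, independent of $j_0$ and $N$, such that the following holds for large $j_0$ and $N\ge j_0+d$. If $D\le t^p$ on $[\tau,T]$, with equality at some time $t_*$, then
\[
\mathcal I(f):=\sum_{j=j_0}^{j_0+d}\frac{I_j(T)}{b_j}\ge c_* .
\]
\end{theorem}

\pf Multiply \eqref{low} by $t^{1-p}$, integrate over $[\tau,t_*]$, and divide by $t_*$. This gives
\begin{equation}\label{duhamel}
1\le\frac{D(\tau)}{\tau^p}+\frac{C_0}{t_*}\sum_j\int_\tau^{t_*}t^{1-p}S_j\,dt+CT .
\end{equation}

Suppose first that $D(\tau)\ge\tau^p/2$. On $\supp\psi$ both $X$ and $|v|$ are comparable to $V_N$, so $a\ge c\,r_N^{2n}t_N^p$. Lemma \ref{lm:pass} with $j=N+1$ and $K=1$ gives $I_N(t_N)\ge c\,a\,u_N^{2s}\ge cb_N$. By \eqref{chain}, $I_{j_0}(T)\ge cb_{j_0}$.

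Otherwise the middle term of \eqref{duhamel} is at least $1/3$. By \eqref{Sj}, the indices with $t_j\notin[t_*/K,Kt_*]$ contribute at most $CK^{-\omega}$ to it. Fix $K$ large. Then for some $j\le N$ with $t_*/K\le t_j\le Kt_*$,
\begin{equation}\label{onej}
\int_\tau^{t_*}t^{1-p}S_j\,dt\ge c\,t_j .
\end{equation}

We remove four parts of this integral, each of which is less than one fifth of the right side. The first is the set of times $t\le c't_j$. By \eqref{Sj} it contributes at most $Cc't_j$, and we fix $c'$ small. At the remaining times $X$ is comparable to $V_j$ on $\Omega_j(t)$, and by Lemma \ref{lm:sens} the integrand of $S_j$ is at most
\[
Ct_j^{-1}\Big(\frac{\varrho_j}{\rho_j}\Big)^{(1-2s)/4}\Big(\frac{1+|v-U_j|}{V_j}\Big)^\beta V_j^{2n}|e| .
\]
Hence the set $\{\varrho_j<\iota\rho_j\}$ contributes at most $C\iota^{(1-2s)/4}t_j$, and we fix $\iota$ small. The set $\{|v-U_j|<1\}$ contributes at most $CV_j^{-\beta}t_j$. The set $\{|v-U_j|>V_j^2\}$ contributes at most $CV_j^{\beta-2n}t_j$. Both are negligible for large $j_0$.

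On what is left, the integrand of $S_j$ is at most $Cu_j^{-2s}r_j^{-2n}H_jf$. So \eqref{onej} gives $I_j(t_*)\ge cb_j$.

Let $d=d(K)$. If $j<j_0+d$, we are done. Otherwise Lemma \ref{lm:transfer} gives $I_{j-d}(t_{j-d})\ge cb_{j-d}$, and \eqref{chain} gives $I_{j_0}(T)\ge cb_{j_0}$.\qed

\section{Solutions with the same initial data}

\noindent{\bf Proof of Theorem \ref{th1}.} Denote the solution of \eqref{reg} by $f^{N,a}$. For $j\le j_0+d$, estimate \eqref{quiet} gives
\[
I_j(T)\le C\rho_jV_j^{\beta-2n}\int_\tau^TD\,dt\le Cb_jT\qquad\text{when }a=0 .
\]
We now fix $j_0$. We take it so large that all the previous statements hold, that $\mathcal I(f^{N,0})<c_*/2$ for all $N$, and that $h_0$ is as small as the theorem requires. The last condition can be met because $G_j(0)$ is supported in $|x|\le2r_j$ and has mass at most $Cu_j^2$.

Let $a_N$ be the supremum of those $a$ such that, for all $a'\in[0,a]$, the solution $f^{N,a'}$ exists on $[\tau,T]$ and satisfies $D\le t^p$. It is finite, since $a\le D(\tau)$. By continuous dependence, $f^{N,a_N}$ satisfies $D\le t^p$ for as long as it exists. By Lemma \ref{lm:high} it therefore exists on $[\tau,T]$.

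Moreover it satisfies $D(t_*)=t_*^p$ for some $t_*$, since otherwise $a_N$ could be increased. Theorem \ref{th:inst} gives $\mathcal I(f^{N,a_N})\ge c_*$. The map $a\mapsto\mathcal I(f^{N,a})$ is continuous. So for every $\lambda\in[c_*/2,c_*]$ there is a solution $f^N=g^N+e^N$ with
\[
D\le t^p\ \text{ on }[t_{N+1},T],\qquad\mathcal I(f^N)=\lambda .
\]

The functions $e^N$ satisfy \eqref{high} uniformly in $N$. By \eqref{eq:e} and \eqref{kpoint}, their time derivatives are locally bounded. Along a subsequence, $e^N$ and its first derivatives in $(x,v)$ converge locally uniformly for $t>0$. The limit $e$ satisfies the pointwise bounds
\begin{equation}\label{elimit}
|e|+|\nabla_{x,v}e|\le Ct^{L_0}\jp{(x,v)}^{-L_0}.
\end{equation}
On compact subsets of $(0,T]\times R^3_x$ we have $g^N=g$ for large $N$. By dominated convergence in \eqref{kernel}, $f=g+e\ge0$ is a $C^1$ solution of the Boltzmann equation for $t>0$.

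By \eqref{elimit}, \eqref{gbounds}, \eqref{approx} and the equation, $e$ and all its first derivatives tend to zero locally uniformly as $t\to0$. Since $g$ is smooth, $f\in C^1([0,T]\times R^6)$, and $f(0)=\varphi+h_0$.

The functions $H_{j_0},\dots,H_{j_0+d}$ are bounded and compactly supported. Hence $\mathcal I(f)=\lambda$, where the time integrals now start at $0$. Different values of $\lambda$ thus give different solutions with the same datum.

It remains to check the stated properties. We have $g_j\le2F_j$ and $F_ju_j^3\le Cr_j^{18}$, while $\log F_j\le Cj$. Together with \eqref{elimit} this gives \eqref{hydro}.

For $t>0$ only finitely many beams are present near any point $x$. So we may integrate the equation against $1$, $v$ and $|v|^2$, which gives the local conservation laws. They extend to $t=0$ by \eqref{hydro}.

The entropy inequality holds for $f^N$ starting from time $t_{N+1}$. By \eqref{elimit} and the bounds on $g_j$, the entropies of $f^N(t_{N+1})$ and $f^N(t)$ converge to those of $f_0$ and $f(t)$. Fatou's lemma applies to the dissipation term. The theorem is proved.\qed

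\medskip
\noindent{\bf Proof of Theorem \ref{th2}.} The functions $\varphi$ allowed in Theorem \ref{th1} are dense among the nonnegative functions in $L^1((1+|x|^2+|v|^2)\,dx\,dv)$, and $h_0$ is arbitrarily small in this space. The solutions of Theorem \ref{th1} are classical and conserve mass. So on $[0,T]$ they are renormalized solutions with zero defect measure.

We use the existence theorem of \cite{AV}, which applies to the kernels \eqref{hyp}. It states that every nonnegative datum with $\iint f(1+|x|^2+|v|^2+|\log f|)<\infty$ has a global, weakly continuous renormalized solution with defect measure, which conserves mass and satisfies the energy and entropy inequalities. By \eqref{hydro} we can apply it to $f(T)$.

Weak continuity and the entropy inequality imply that $f(T)$ is attained strongly in $L^1$. Hence the two pieces join to a global renormalized solution. These global solutions are already distinct on $[0,T]$.\qed

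\end{document}
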